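# The sharpness conjecture for wavefront sets of global Arthur packets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jiang conjectured that every global Arthur packet of a quasi-split classical group contains a square-integrable automorphic representation whose top Fourier coefficient is attached to the dual of Arthur's nilpotent orbit. We prove this for all quasi-split unitary groups over number fields. For symplectic and orthogonal groups we prove it under an explicit non-vanishing condition on quadratic twists of central $L$-values, which is empty for many parameters. For an infinite family of parameters the condition is also necessary. This gives a non-empty packet of $\mathrm{Sp}_8$ over $\mathbb Q$ for which the conjecture is false.

## 1. Introduction

Let $G$ be a quasi-split unitary, symplectic or special orthogonal group over a number field $F$. Its discrete spectrum is partitioned by Arthur parameters
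$$\psi=(\tau_1,b_1)\boxplus\cdots\boxplus(\tau_r,b_r),$$
where $\tau_i$ is a cuspidal representation of $\mathrm{GL}_{a_i}$ [Ar, Mok]. Let $\mathcal A(\psi)$ be the space of square-integrable automorphic forms with parameter $\psi$. Let $\eta(\psi)$ be the Barbasch–Vogan dual of the partition $[b_1^{a_1}\cdots b_r^{a_r}]$. For an automorphic representation $\pi$, let $\mathfrak p(\pi)$ be the set of partitions of the nilpotent orbits that support a nonzero Fourier coefficient of $\pi$. Let $\mathfrak p^m(\pi)$ be its set of maximal elements.

Jiang's conjecture [J, Conjecture 4.2] has two parts.

* **Upper bound.** If $\pi\subset\mathcal A(\psi)$, then every element of $\mathfrak p(\pi)$ is at most $\eta(\psi)$.
* **Sharpness.** Some $\pi\subset\mathcal A(\psi)$ has $\eta(\psi)\in\mathfrak p(\pi)$.

**Previous results.** Liu and Xu [LX], and independently Tsiokos [Ts], proved the analogue for isobaric representations of $\mathrm{GL}_n$. Jiang and Liu proved the upper bound in general [JL3]. Sharpness is known when all $b_i=1$, by the automorphic descent of Ginzburg, Rallis and Soudry [GRS, JL1]. It is also known for some special residual families, such as $(\tau,2b)\boxplus(1,1)$ with $L(\frac12,\tau)\neq0$ [L, JL2]. There has been recent progress on the local conjecture [LS, AC, AIMV], but local models do not produce global Fourier coefficients.

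**Theorem A.** *Let $G$ be a quasi-split unitary group. For every $\psi$ there is an irreducible $\pi\subset\mathcal A(\psi)$ with $\mathfrak p^m(\pi)=\{\eta(\psi)\}$.*

Put $\lambda_k=\sum_{b_i\ge k}a_i$. Call an integer *good* if it is odd (orthogonal groups) or even (symplectic groups), and *bad* otherwise. For unitary groups every integer is good. Quadratic characters may be trivial. Consider the following condition.

> **(T)** Suppose that $\lambda_k$ is good, and that the $\tau_i$ with $b_i=k$ exist and are of symplectic type. Then there is a quadratic character $\chi$ such that $L(\frac12,\tau_i\otimes\chi)\ne0$ for all these $\tau_i$, and $(\chi,k+1)$ is not a summand of $\psi$.

**Theorem B.** *Let $G$ be a quasi-split symplectic or special orthogonal group. If $\psi$ satisfies* (T) *for every $k$, there is an irreducible $\pi\subset\mathcal A(\psi)$ with $\mathfrak p^m(\pi)=\{\eta(\psi)\}$.*

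Condition (T) is empty if all $b_i$ have the same parity. This covers all simple parameters and all parameters built from quadratic characters. It is also empty for orthogonal groups if all $a_i$ are even. It cannot be dropped in general.

**Theorem C.** *Let $\tau_1,\dots,\tau_r$ be distinct and of symplectic type, and let $\psi=(\tau_1,2)\boxplus\cdots\boxplus(\tau_r,2)\boxplus(1,1)$.*

1. *Sharpness holds for $\psi$ if and only if $\prod_iL(\frac12,\tau_i\otimes\chi)\neq0$ for some quadratic $\chi$.*
2. *Let $F=\mathbb Q$ and $r=2$, and let $\tau_1,\tau_2$ come from the level one cusp forms of weights $12$ and $18$. Then $\mathcal A(\psi)\ne0$, but sharpness fails for this parameter of $\mathrm{Sp}_8$.*

We do not prove that (T) is necessary for every parameter. We use the classification of the discrete spectrum, as does the statement of the conjecture. We do not assume the Ramanujan conjecture.

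**Method.** Put $\psi^\pm=\boxplus_i(\tau_i,b_i\pm1)$, omitting blocks of size $0$. We pass from $\psi^-$ to $\psi^+$ by residues of Eisenstein series, and then from $\psi^+$ to $\psi$ by descent. Taking the residues in decreasing order of $b_i$ avoids all the central values $L(\frac12,\tau_i\times\tau_j)$. This order is suggested by Mœglin's work on the residual spectrum [Mœ]. The descent is usually not cuspidal, and Lemma 3.1 is what makes it square-integrable.

## 2. Conventions

Let $E=F$, or let $E/F$ be quadratic in the unitary case. Put $\nu=|\det|_{\mathbb A_E}$, and fix a nontrivial character $\mathbf e$ of $F\backslash\mathbb A$. For a Hermitian, quadratic or symplectic space $V$, write $G(V)$ for $\mathrm U(V)$, $\mathrm{SO}(V)$, $\mathrm{Sp}(V)$ or the metaplectic group $\mathrm{Mp}(V)$. Forms on $\mathrm{Mp}$ are genuine. We identify genuine functions on its general linear Levi factors with ordinary functions by the Weil index.

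We say that $\mathrm{SO}_{2n}$ and $\mathrm{Sp}$ have *type O*, and that $\mathrm{SO}_{2n+1}$ and $\mathrm{Mp}$ have *type S*. A *parameter* is a sum of distinct blocks $(\tau_i,b_i)$, where $\tau_i$ is unitary cuspidal on $\mathrm{GL}_{a_i}(\mathbb A_E)$ and isomorphic to its conjugate dual $\tau_i^*$. Put $N=\sum a_ib_i$. The sign $\operatorname{sign}(\tau_i)(-1)^{b_i-1}$ must be $+1$ in type O, $-1$ in type S, and $(-1)^{N-1}$ for unitary groups. The determinant of $\psi$ is trivial for $\mathrm{Sp}$, and is the discriminant character for $\mathrm{SO}_{2n}$.

We need the following part of the classification [Ar, Mok, GI].

> **(Cl)** Every discrete automorphic representation has, at almost all places, the Satake parameters of a parameter $\psi$. For each $\psi$ only finitely many infinitesimal characters occur.

For $\mathrm{Mp}$, the finiteness follows from the stable range theta lifting used to prove [GI, Theorem 1.1].

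The orthogonal or symplectic collapse of a partition is given recursively by
$$\langle n_1,n_2,\dots\rangle=\begin{cases}(n_1,\langle n_2,\dots\rangle)&n_1\text{ good},\\ (n_1,n_1,\langle n_3,\dots\rangle)&n_1=n_2\text{ bad},\\ (n_1-1,\langle n_2+1,n_3,\dots\rangle)&n_1\text{ bad},\ n_1>n_2,\end{cases}\tag{2.1}$$
with $\langle1\rangle=\emptyset$ in the symplectic case. Then $\eta(\psi)$ is $(\lambda_1,\lambda_2,\dots)$ for unitary groups, $\langle\lambda_1,\lambda_2,\dots\rangle$ in type O, and $\langle\lambda_1+1,\lambda_2,\dots\rangle$ in type S [Ac, §3]. For $\mathrm{Mp}$ we take this as the definition.

We regard $f\in\mathfrak g$ as a linear form by the trace pairing. The *integral of $\varphi$ over $(\mathfrak n,f)$* is the function
$$g\mapsto\int_{[\exp\mathfrak n]}\varphi(ng)\,\mathbf e(-f(\log n))\,dn .$$
A pair $(h,f)$ is *neutral* if it extends to an $\mathfrak{sl}_2$-triple with $[h,f]=-2f$. The Fourier coefficient attached to $f$ is the integral over $(\mathfrak g^h_{\ge2},f)$.

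## 3. A criterion for square-integrability

A flag of isotropic subspaces of $V$ gives a Levi subgroup $\mathrm{GL}_{n_1}\times\cdots\times\mathrm{GL}_{n_l}\times G(V')$. We allow all flags, so both Siegel parabolics of split $\mathrm{SO}_{2n}$ are included. Constant terms are normalized by $\delta^{-1/2}$.

Let $\rho_j$ be cuspidal on $\mathrm{GL}_{n_j}$, and unitary up to the twist $\nu^{x_j}$ with $x_j\in\mathbb R$. Call $(\rho_1,\dots,\rho_l)$ a *word* of an automorphic form $\varphi$ if some such constant term has a nonzero generalized $\rho_1\otimes\cdots\otimes\rho_l$-isotypic component. The *slope* of the word is $\sum n_jx_j/\sum n_j$. Initial parts of words are words. We use two standard facts.

* $\varphi$ is square-integrable if and only if all its words have negative slope [MW2, I.4.11].
* A form on $\mathrm{GL}_n$ that is square-integrable modulo the centre lies in a sum of Speh representations. Each of these has a single word of total size $n$, of the form $(\rho\nu^x,\rho\nu^{x+1},\dots,\rho\nu^y)$ [MW1].

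Say that $\varphi$ is *of type $\psi$* if, for almost all $v$, every irreducible unramified subquotient of the $G(F_v)$-module it generates has the Satake parameter of $\psi$. Suppose that a discrete representation of a Levi subgroup occurs in a constant term of such a form. By (Cl) and [JS1], its transfer to $\mathrm{GL}_N$ has the same cuspidal support as $\psi$. In particular, every letter of a word of $\varphi$ is some $\tau_i\nu^x$ with $x\in\frac12\mathbb Z$.

**Lemma 3.1.** *If $\varphi$ is of type $\psi$ and is not square-integrable, then it has a word $(\tau\nu^x,\tau\nu^{x+1},\dots,\tau\nu^y)$ with $x+y\ge1$.*

*Proof.* Suppose first that some slope is positive. Among the words of maximal slope, choose one of least total size $n$. Take the component of the constant term along $\mathrm{GL}_n\times G(V')$ with the central exponent of this word. All proper initial parts of its words have smaller slope. So on $\mathrm{GL}_n$ it is square-integrable modulo the centre, and we obtain a word of the required shape with $x+y>0$. Since $x+y\in\mathbb Z$, we are done.

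Otherwise all slopes are at most $0$, and some slope is $0$. Choose a word that is a concatenation of as many sequences of slope $0$ as possible. Take the constant term along the Levi subgroup with one general linear factor for each sequence, and then its component with these unitary central exponents. By maximality, this component is square-integrable modulo the centre. Hence $\psi$ has the cuspidal support of a sum of blocks $(\rho,c)\boxplus(\rho^*,c)\boxplus\cdots$. A sum of blocks is determined by its cuspidal support. This is a contradiction, since the blocks of $\psi$ are distinct and conjugate self-dual. ∎

**Lemma 3.2.** *If a word contains adjacent letters $\tau\nu^x,\tau\nu^y$ with $y-x>1$, then interchanging them gives a word.*

*Proof.* Merge the two factors into one factor $\mathrm{GL}_{2a}$. Take the component with this cuspidal support, keeping the other letters fixed. If the interchanged sequence were not a word, this component would be square-integrable on $\mathrm{GL}_{2a}$ modulo the centre. That forces $y-x=1$. ∎

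## 4. Local preliminaries

Let $v$ be a finite place outside a large finite set, inert in the unitary case. Each $\tau_{i,v}$ is induced from unramified characters $\chi$ with $|\operatorname{Re}\chi|<\frac12$. So $\psi_v$ is a sum of $\lambda_1$ local blocks $(\chi,b)$. Let $\kappa$ be the nontrivial unramified quadratic character of $E_v^\times$. The *segment* $\chi[x,y]$ is the character of $\mathrm{GL}_{y-x+1}$ with Jacquet module $\chi\nu^x\otimes\cdots\otimes\chi\nu^y$.

Pair $(\chi,b)$ with $(\chi^{-1},b')$, where $b'=b$ if $\chi^2\ne1$, and $b'\equiv b\pmod 2$ if $\chi^2=1$. A pair gives the segment $\chi[-\frac{b-1}2,\frac{b'-1}2]$. Self-dual blocks of the wrong sign have even multiplicity. So at most one block with $\chi=1$ and one with $\chi=\kappa$ remain unpaired, and they have the sign prescribed in §2. An unpaired block gives the *half segment* $\chi[-\frac{b-1}2,-\frac12]$ for even $b$, or $\chi[-\frac{b-1}2,-1]$ for odd $b$. The unramified representation with parameter $\psi_v$ is a subquotient of the representation induced from all these segments.

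The geometric lemma describes the Jacquet modules of this induced representation along $\mathrm{GL}_1^n\times G(V')$. Each segment $\chi[x,y]$ is cut into a left, a middle and a right piece, possibly empty. If the middle piece is $\chi[z,z']$, the segment contributes the two increasing strings
$$\chi[x,z-1]\qquad\text{and}\qquad\chi^{-1}[-y,-z'-1].\tag{4.1}$$
The characters of $\mathrm{GL}_1^n$ form a shuffle of these strings. The representation of $G(V')$ is induced from the middle pieces.

The next lemma is a form of the Bruhat argument of [LX, §5].

**Lemma 4.1.** *Over a $p$-adic field, let $\sigma$ be a subquotient of a representation induced from a character of a parabolic subgroup $P$. Suppose that $\sigma$ has nonzero twisted coinvariants for a neutral pair $(h,f)$. Then $f$ is rationally conjugate into the nilradical of $\mathfrak p$. In particular:*

* *the Jordan blocks of $f$ are no longer than the number of steps in the full flag of $P$;*
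* *the number of absolute roots of the Levi of $P$ is at most the codimension of the orbit of $f$ in the nilpotent cone.*

*Proof.* By exactness and Bernstein's localization principle [BZ1, §6], $f$ vanishes on $\mathfrak g^h_{\ge2}\cap\mathfrak p'$ for some rational conjugate $\mathfrak p'$. Hence the nilradical of $\mathfrak p'$ meets $f+\mathfrak g^h_{\ge-1}$. The union of the conjugates of the nilradical is a closed cone. Apply $t^2\operatorname{Ad}(t^h)$ and let $t\to0$. ∎

**Lemma 4.2.** *If $b_1\ge\dots\ge b_i$, then at every place the Whittaker functional of*
$$J_i=\tau_i\nu^{-b_i/2}\times\cdots\times\tau_1\nu^{-b_1/2}$$
*is nonzero on every nonzero subrepresentation.*

*Proof.* Each $\tau_{j,v}$ is a product of essentially square-integrable representations with exponents in $(-\frac12,\frac12)$. Two factors of $J_i$ that are out of Langlands order have exponents differing by less than $1$. Their product is irreducible, so they can be interchanged. Thus $J_i$ is a standard module, and the assertion is in [JS2, Ja]. ∎

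**Lemma 4.3.** *Let $\Xi$ be a space of smooth functions on $\mathrm{GL}_m(E)\backslash\mathrm{GL}_m(\mathbb A_E)$, stable under right translation. If the Whittaker coefficient vanishes on $\Xi$, then $\Xi$ has no nonzero Whittaker functional at any finite place.*

*Proof.* Let $P$ be the parabolic subgroup of type $(m-1,1)$. Restriction to $P(\mathbb A_E)$ is injective on $\Xi$, by weak approximation on projective space. Let $\varphi^{(k)}$ be the partial Whittaker integral over the last $k$ columns, and put $\Xi_k=\{\varphi:\varphi^{(k)}|_{P(\mathbb A_E)}=0\}$. Then $0=\Xi_0\subset\cdots\subset\Xi_{m-1}=\Xi$.

For $\varphi\in\Xi_{k+1}$, Fourier expansion shows that $\varphi^{(k)}|_{P(\mathbb A_E)}$ is left invariant under the next column. So, as a module for the local mirabolic group, $\Xi_{k+1}/\Xi_k$ embeds in a module of the form $(\hat\Phi^+)^k\Psi^+(Y)$. Such a module is killed by the exact functor $(\Phi^-)^{k+1}$ [BZ2, 3.2]. ∎

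## 5. Residues

**Proposition 5.1.** *Let $\pi$ be discrete on $G(V)$, let $\tau\cong\tau^*$ be unitary cuspidal, and let $s_0>0$. Suppose that $\tau\nu^{s_0}\rtimes\pi$ has the Satake parameters of a parameter $\psi'$. For a holomorphic section $\phi_s$ of $\tau\nu^s\rtimes\pi$, every polar Laurent coefficient of the Eisenstein series $E(\phi_s)$ at $s_0$ lies in $\mathcal A(\psi')$.*

*Proof.* Such a coefficient $R$ is an automorphic form of type $\psi'$. By the constant term formula [MW2, II.1.7; BL], a word of $E(\phi_s)$ for generic $s$ is a word of $\pi$, possibly empty, with at most one letter $\tau\nu^{\pm s}$ inserted. The words of $R$ are specializations of these.

Suppose that $R$ is not square-integrable, and take a word as in Lemma 3.1. The words of $\pi$ have negative slope, so this word contains an inserted letter $\tau\nu^{s_0}$. It is therefore $(\tau\nu^x,\dots,\tau\nu^y)$ with $x\le s_0\le y$. There are three cases.

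* If $y>s_0$, then $\pi$ has the word $(\tau\nu^x,\dots,\tau\nu^{s_0-1},\tau\nu^{s_0+1})$. Lemma 3.2 moves the last letter to the front. This gives $\pi$ a word of positive slope.
* If $y=s_0>x$, then $\pi$ has the word $(\tau\nu^x,\dots,\tau\nu^{y-1})$. Hence $x+y<1$.
* If $x=y=s_0$, the only term of the constant term specializing to this word is $\phi_s$ itself. It has no pole.

Each case is a contradiction. ∎

**Proposition 5.2.** *Let the blocks $(\tau_i,b_i)$ of $\psi$ be distinct, and put $m=\sum a_i$. Let $\beta$ be empty, or let $E=F$ and $\beta=(\chi,1)$ with $L(\frac12,\tau_i\otimes\chi)\ne0$ whenever $b_i=1$. Let $W$ be the sum of $V_0$ and $m$ hyperbolic planes. Suppose that $\psi^-\boxplus\beta$ and $\psi^+\boxplus\beta$ are parameters for $G(V_0)$ and $G(W)$.*

*Let $\pi_0\subset\mathcal A(\psi^-\boxplus\beta)$ be irreducible, with a nonzero Fourier coefficient attached to $f_0$. Then there is an irreducible $\Pi\subset\mathcal A(\psi^+\boxplus\beta)$ on which the following composite is nonzero: the constant term along $\mathrm{GL}_m\times G(V_0)$, the Whittaker coefficient on $\mathrm{GL}_m$, and the $f_0$-coefficient on $G(V_0)$.*

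*Proof.* Order the blocks so that $b_1\ge\dots\ge b_r$, and put
$$\psi_i=\boxplus_{j\le i}(\tau_j,b_j+1)\ \boxplus\ \boxplus_{j>i}(\tau_j,b_j-1)\ \boxplus\ \beta,\qquad T_i=(\tau_i\nu^{-b_i/2},\dots,\tau_1\nu^{-b_1/2}).$$
The blocks of $\psi_i$ are distinct. Starting from $\Pi_0=\pi_0$, we construct irreducible $\Pi_i\subset\mathcal A(\psi_i)$ such that the $T_i$-component of the constant term is an embedding $c_i:\Pi_i\hookrightarrow J_i\rtimes\pi_0$.

Put $\tau=\tau_i$ and $s_0=b_i/2$. Consider the intertwining operator
$$M(s):\tau\nu^s\rtimes\Pi_{i-1}\to\tau\nu^{-s}\rtimes\Pi_{i-1}.$$
For even orthogonal groups and odd $a_i$ we have $V_0\ne0$, and in the source we replace $\Pi_{i-1}$ by its outer conjugate.

*Step 1: local non-vanishing.* Let $v$ be any place. Through $c_{i-1}$, the operator $M_v(s)$ is the restriction of a composite
$$\tau\nu^s\times J_{i-1}\rtimes\pi_0\xrightarrow{M'}J_{i-1}\times\tau\nu^{-s}\rtimes\pi_0\xrightarrow{M''}\tau\nu^{-s}\times J_{i-1}\rtimes\pi_0 .$$
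Let $\Omega'_s$ and $\Omega_s$ be Jacquet's Whittaker functionals on the general linear parts of the second and third terms. They are entire in $s$. Shahidi's local coefficient is defined by $\Omega'_s=C_v(s)\,\Omega_s\circ M''$ [Sh]. For large $\operatorname{Re}s$, the integrals defining $M'$ and $\Omega_s'$ combine to give
$$C_v(s)\,\Omega_s\big((M_v(s)\phi_s)(1)\big)=\int_{U(F_v)}(\Omega_\tau\otimes\Omega_{J_{i-1}})\big(\phi_s(w^{-1}u)\big)\,\overline{\mathbf e_U(u)}\,du .$$
Here $U$ is the unipotent radical of the inducing maximal parabolic, $\mathbf e_U$ is a character of $U$, and both sides take values in $\pi_{0,v}$.

By Lemma 4.2, $\Omega_\tau\otimes\Omega_{J_{i-1}}$, composed with evaluation at $1$, is nonzero on $\tau_v\otimes\Pi_{i-1,v}$. For a suitable smooth section supported in the open cell, the right side is therefore a nonzero constant. Hence $C_v(s)M_v(s)$ does not vanish at $s_0$, though it may have a pole there. By density, the same holds on $K$-finite sections.

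*Step 2: $M(s)$ has a pole at $s_0$.* Let $S$ be a large finite set of places. We use the Gindikin–Karpelevich formula (see [Ga] for $\mathrm{Mp}$) and Shahidi's functional equation [Sh], which up to a nonzero constant reads
$$\prod_{v\in S}C_v(s)=\prod_{j<i}\frac{L^S(s-\frac{b_j}2,\tau\times\tau_j^\vee)}{L^S(1-s+\frac{b_j}2,\tau^\vee\times\tau_j)}.$$
On sections spherical outside $S$, they show that $M(s)$ is $\bigotimes_{v\in S}C_v(s)M_v(s)$ times
$$\prod_{j<i}\frac{L^S(1-s+\frac{b_j}2,\tau^\vee\times\tau_j)}{L^S(1+s+\frac{b_j}2,\tau\times\tau_j^\vee)}\ \prod_{\substack{j\ge i\\ b_j>1}}\frac{L^S(1+s-\frac{b_j}2,\tau\times\tau_j^\vee)}{L^S(s+\frac{b_j}2,\tau\times\tau_j^\vee)}\cdot\frac{L^S(s,\tau\otimes\chi)}{L^S(s+1,\tau\otimes\chi)}\cdot\frac{L^S(2s,\tau,\varrho)}{L^S(2s+1,\tau,\varrho)}.$$
The $\chi$-factor is omitted if $\beta$ is empty. Here $\varrho$ is $\Lambda^2$ in type O, $\mathrm{Sym}^2$ in type S, and the Asai representation of sign $(-1)^{\dim W}$ for unitary groups.

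At $s_0$ the denominators converge absolutely. By our ordering of the $b_j$, every numerator is evaluated at a real point $\ge1$, where it does not vanish [JS1, Sh]. The one exception is $L^S(\frac12,\tau\otimes\chi)$ when $b_i=1$, and this is nonzero by hypothesis. If $b_i>1$, the factor $j=i$ has a pole. If $b_i=1$, then $L^S(2s,\tau,\varrho)$ has a pole, because $(\tau,2)$ is a block of $\psi_i$. With Step 1, this proves the claim.

*Step 3: $T_i$ is not a word of $\Pi_{i-1}$.* Suppose it is, and take $v$ as in §4. Then a shuffle of strings (4.1) for $\psi_{i-1}$ begins with the $a_1+\dots+a_i$ characters of $T_{i,v}$. Each of these has real part less than $1$ plus that of any earlier one. So each must be the first character of its string. All of them have real part less than $-\frac{b_i-1}2$.

A first character of a string either has positive real part, or is $\chi'\nu^{-(b-1)/2}$ for a local block $(\chi',b)$. Each local block is used at most once. Only the $a_1+\dots+a_{i-1}$ local blocks coming from $j<i$ can give real part less than $-\frac{b_i-1}2$. This is a contradiction.

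*Step 4: the induction.* We have $\tau\nu^{\pm s_0}\not\cong\tau_j\nu^{-b_j/2}$ for $j<i$. Together with Step 3, this shows that the only term in the constant term of $E(\phi_s)$ that specializes to $T_i$ is $c_{i-1}\circ M(s)\phi_s$. Choose $\phi_s$ so that $M(s)\phi_s$ has a pole, of order $e\geq1$. By Proposition 5.1, the coefficient of $(s-s_0)^{-e}$ in $E(\phi_s)$ lies in $\mathcal A(\psi_i)$. Its $T_i$-component is a nonzero element of $J_i\rtimes\pi_0$. A suitable irreducible summand of the representation it generates is $\Pi_i$.

Finally let $\Pi=\Pi_r$. The constant term followed by the $f_0$-coefficient gives a space $\Xi$ of forms on $\mathrm{GL}_m$, and $c_r$ gives a nonzero map $\Xi\to J_r$. By Lemmas 4.2 and 4.3, the Whittaker coefficient is nonzero on $\Xi$. ∎

## 6. Descent

### 6.1. Deformation of Fourier coefficients

We adapt the deformation method of Gomez, Gourevitch and Sahi [GGS]. Let $(h_1,f_1)$ be a neutral pair, and let $Z$ be a rational semisimple element commuting with it. Let $\mathfrak g_{i,j}$ be the space of $(h_1,Z)$-weight $(i,j)$. Let $\mathfrak u$ be a $Z$-stable subalgebra of the centralizer of $(h_1,f_1)$, with positive $Z$-weights. Put
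$$\mathfrak n_t=\mathfrak u+\bigoplus_{i+tj>1}\mathfrak g_{i,j},\qquad \mathfrak y_t^\pm=\bigoplus_{i+tj=1,\ \pm j>0}\mathfrak g_{i,j}.$$
Then $\mathfrak n_{t\pm\epsilon}=\mathfrak n_t+\mathfrak y_t^\pm$ for small $\epsilon>0$. Let $\mathcal F_t$ be the integral over $(\mathfrak n_t,f)$, in either of two situations:

1. $f=f_1$ and $t>0$;
2. $0<t\le1$, the $Z$-weights of $\mathfrak u$ are at least $2$, and $f-f_1$ vanishes on $\mathfrak g_{i,j}$ unless $i\le0$ and $i+j=2$.

**Lemma 6.1.** *If $\mathcal F_t\varphi\ne0$, then $\mathcal F_{t'}\varphi\neq0$ for $0<t'<t$.*

*Proof.* Put $\mathfrak a_t=\mathfrak u+\bigoplus_{i+tj\ge1}\mathfrak g_{i,j}$. Comparing weights gives $[\mathfrak a_t,\mathfrak a_t]\subset\mathfrak n_t$ and $f([\mathfrak a_t,\mathfrak n_t])=0$. In situation 2 this uses that $i\le0$ and $i+tj\ge1$ imply $i+j\ge1$.

Clearly $\mathcal F_{t+\epsilon}\varphi\ne0$ implies $\mathcal F_t\varphi\ne0$. Now let $0\ne y\in\mathfrak y_t^-$, and let its component of least $h_1$-weight lie in $\mathfrak g_{i,j}$. Since $i>1$, there is $x\in\mathfrak g_{2-i,-j}\subset\mathfrak a_t$ with $f([x,y])=f_1([x,y])\ne0$. So every rational linear form on $\mathfrak y_t^-$ is $f([x,\cdot])$ for some $x\in\mathfrak a_t(F)$. Hence every Fourier coefficient of $\mathcal F_t\varphi$ along $\mathfrak y_t^-$ is a left translate of $\mathcal F_{t-\epsilon}\varphi$. So $\mathcal F_t\varphi\ne0$ implies $\mathcal F_{t-\epsilon}\varphi\neq0$. Finally, $\mathfrak n_t$ changes at only finitely many $t$. ∎

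In situation 1 with $\mathfrak u=0$, this recovers a fact from [GGS]. If $f$ has weight $-2$ for a rational semisimple $S$, and the integral over $(\mathfrak g^S_{>1},f)$ is nonzero, then the Fourier coefficient attached to $f$ is nonzero.

### 6.2. Non-vanishing of the descent

Let $W=V_1\perp V$ with $\dim V_1=d$. Let $(h_1,f_1)$ be a neutral pair in $\mathfrak g(V_1)$, with $f_1$ a single Jordan block. Let $\Pi$ be an automorphic representation of $G(W)$. Its *descent* $\mathcal D$ is the following space of functions on $G(V)$ [GRS].

For odd $d$, restrict the $f_1$-coefficients of $\Pi$ to $G(V)$. For even $d$, the space $\mathfrak g^{h_1}_1\cong V$ is symplectic over $F$, and the $f_1$-coefficients are functions on a Jacobi group. We integrate them over the Heisenberg group against the conjugates of theta series $\theta_\Phi$. In the unitary case the theta series depend on a conjugate-symplectic character $\mu$.

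Let $d$ be even. Let $U\subset G(V)$ be unipotent, with a character $\mathbf e_U$ of $[U]$, and let $L\subset V$ be a $U$-stable Lagrangian $F$-subspace. Unfolding the theta series shows that the $(U,\mathbf e_U)$-coefficient of the descent of $\varphi$ is
$$\int_{L(\mathbb A)\backslash V(\mathbb A)}\varphi^{U,L}(xg)\,\overline{\theta_\Phi^L(xg)}\,dx.\tag{6.1}$$
Here $\varphi^{U,L}$ is the $f_1$-coefficient, integrated further over $[U\ltimes L]$ against $\mathbf e_U$. The function $\theta^L_\Phi$ is the constant term along $L$, and it is an arbitrary Schwartz function on a complement of $L$.

**Lemma 6.2.** *Let $(h_2,f_2)$ be neutral in $\mathfrak g(V)$. Let $f$ have weight $-2$ for $h_1+h_2$, with component $f_2$ in $\mathfrak g(V)$, and suppose that $f-f_1$ has only nonnegative $h_1$-weights. If the integral over $(\mathfrak g^{h_1+h_2}_{>1},f)$ is nonzero on $\Pi$, then $\mathcal D$ has a nonzero Fourier coefficient attached to $f_2$.*

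*Proof.* Apply Lemma 6.1 in situation 2, with $Z=h_2$ and $\mathfrak u=\mathfrak g(V)^{h_2}_{\ge2}$. We get $\mathcal F_\epsilon\ne0$. For odd $d$ this is the assertion.

For even $d$, $\mathcal F_\epsilon$ also integrates over the part $V_{>0}$ of positive $h_2$-weight. Let $L$ be the sum of $V_{>0}$ and a Lagrangian of the weight zero space. Expand along this Lagrangian, and conjugate by rational vectors of weight zero. This gives $\varphi^{U,L}\ne0$, and (6.1) applies. ∎

### 6.3. The parameter of the descent

Let $\Pi\subset\mathcal A(\Psi)$ be irreducible, put $M=\lambda_1(\Psi)$, and assume that $G(V)$ is quasi-split. We use the following values of $d$.

| $G(W)$ | $G(V)$ | $d$ |
|---|---|---|
| $\mathrm U$ | $\mathrm U$ | $M$ |
| $\mathrm{SO}_{\rm even}$ | $\mathrm{SO}_{\rm odd}$ | $M-1$ |
| $\mathrm{Sp}$, $M>1$ | $\mathrm{Mp}$ | $M-1$ |
| $\mathrm{SO}_{\rm odd}$, $M$ even | $\mathrm{SO}_{\rm even}$ | $M+1$ |
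| $\mathrm{Mp}$, $M$ odd | $\mathrm{Sp}$ | $M+1$ |

Put $\xi=1$ for odd $d$. For even $d$, let $\xi$ be the twist on general linear Levi factors contributed by $\overline{\theta_\Phi}$. It is $\mu^{-1}$ in the unitary case, and is quadratic otherwise.

**Proposition 6.3.** *No partition in $\mathfrak p(\Pi)$ has a part larger than $d+1$. If $\mathcal D\ne0$, then $\Psi^-\otimes\xi$ is a parameter for $G(V)$, and all $K$-isotypic components of elements of $\mathcal D$ lie in $\mathcal A(\Psi^-\otimes\xi)$.*

*Proof.* Take $v$ as in §4, with $W$ split in the orthogonal case. Except for $\mathrm{Mp}$, represent an unpaired block with $\chi=1$ by the trivial representation of a classical factor $G(W_0)$. The number $n$ of remaining segments satisfies $2n\le d$. The exception is $\mathrm{SO}_{\rm even}$, where $2n=d+1$ and $W_0=0$. The first assertion now follows from Lemma 4.1.

*Step 1: constant terms.* Write $V=X\oplus V'\oplus X^*$ with $X$ isotropic. Use situation 1 of §6.1, with $Z=1$ on $X$, $Z=-1$ on $X^*$, and $\mathfrak u$ the nilradical of the stabilizer of $X$ in $\mathfrak g(V)$. Then $\mathcal F_\epsilon$ computes the constant term of $\mathcal D$ along $X$. For even $d$ it does so through (6.1), with $L\supset X$. For $t>d$, $\mathcal F_t$ is the constant term of $\Pi$ along $X$, followed by the $f_1$-coefficient.

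There are $\lfloor\frac{d-1}2\rfloor$ values $t<d$ at which $\mathfrak n_t$ changes. At each of them $\mathfrak y_t^-\cong X^*$ is dual to $\mathfrak n_{t+\epsilon}/\mathfrak n_t\cong X$. Fourier expansion gives the root exchange formula of [GRS, §7.1]:
$$\mathcal F_{t-\epsilon}\varphi(g)=\int_{\mathfrak y_t^-(\mathbb A)}\mathcal F_{t+\epsilon}\varphi(\exp(y)g)\,dy.\tag{6.2}$$

At $t=d$ we have $\mathfrak y_d^-=0$, and we expand $\mathcal F_d\varphi$ along $\mathfrak n_{d+\epsilon}/\mathfrak n_d\cong X$. A nonconstant term is an integral over $(\mathfrak g^S_{>1},f_1+f')$, where $S=h_1+(d+1)Z$. Here $f'$ maps $X$ onto the top weight line of $V_1$, and the bottom line into $X^*$. Thus $f_1+f'$ has $S$-weight $-2$ and a Jordan block of size $d+2$. These terms vanish by the first assertion, so $\mathcal F_{d-\epsilon}=\mathcal F_{d+\epsilon}$ on $\Pi$.

Now compare left translations by the centre of $\mathrm{GL}(X)$. The normalizing factors $\delta^{1/2}$ for $W$ and $V$ differ by $\nu^{d/2}$. Each integral (6.2) contributes $\nu^{-1}$. For even $d$, (6.1) contributes $\nu^{-1}\cdot\xi\nu^{1/2}$. The total is $\xi\nu^{1/2}$ in both cases. Hence the constant terms of $\mathcal D$ are finite under the split centre of $\mathrm{GL}(X)$, and their exponents are exponents of $\Pi$ multiplied by $\nu^{1/2}$. Since $\Pi$ is square-integrable,
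$$\text{every slope of }\mathcal D\text{ is less than }\tfrac12.\tag{6.3}$$

*Step 2: Satake parameters.* Let $v$ be as in §4, and write $D_d$ for the local descent functor. The deformation of Step 1 applies to coinvariants, with $X$ a line. The root exchanges become isomorphisms, with the same moduli. At $t=d$ the nontrivial characters form one $\mathrm{GL}(X)$-orbit, and $(S,f_1+f')$ is neutral. If $\mathsf r$ is the normalized Jacquet functor along $X$, we get an exact sequence
$$0\to C_c^\infty(E_v^\times)\otimes D_{d+2}\Pi_v\to \mathsf r\,D_d\Pi_v\to\xi\nu^{1/2}\otimes D_d\,\mathsf r\,\Pi_v\to0 .$$

Iterate until only the anisotropic kernel $V_{\rm an}$ of $V_v$ is left. We must examine the constituents $\zeta\otimes\sigma$ of Jacquet modules of $\Pi_v$ with the following properties. First, $\zeta$ is a sequence of characters. Second, $\sigma$ is a representation of $G(W')$, where $W'=V_1'\perp V_{\rm an}$ and $V_1'$ is the sum of $V_1$ and a hyperbolic space. Third, $D_{d'}\sigma\ne0$, where $d'=\dim V_1'$.

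We claim that $d'=d$, and that every paired segment has a middle piece of length one. Let $k$ be the number of pairs. In each case we apply Lemma 4.1 to $\sigma$.

* **Unitary groups.** An unpaired block with odd $b$ occurs exactly when $\dim W$ is odd, and then $\chi=1$. Represent it by the trivial representation of $\mathrm U_b$. There is at most one unpaired block with even $b$; represent it by its half segment. The orbit $[d']$ or $[d',1]$ has codimension at most $2$. So all middle pieces have length at most $1$, and the remaining classical factor is $\mathrm U_0$ or $\mathrm U_1$. Hence $\dim W'\le d+1$, and $\dim W'\le d-1$ if some middle piece is empty. The claim follows, also for the half segment.

* **$\mathrm{Sp}$ and split $\mathrm{SO}_{\rm even}$.** The orbit is regular. For $\mathrm{Sp}$, represent the unpaired block $(1,b)$ by a trivial representation. The middle pieces have length at most $1$, and no classical factor remains. So $\dim W'\le 2k$. Since $2k=d$ for $\mathrm{Sp}$ and $2k=d+1$ for $\mathrm{SO}_{\rm even}$, the claim follows.

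* **$\mathrm{Mp}$.** There is one unpaired block $(\chi,b)$, and $d=2k+2$. Represent this block by an even Weil representation. It is a subquotient of the representation induced from its half segment, and its Jacquet modules are even Weil representations of smaller rank. The orbit is regular, so the same count proves the claim and leaves a Weil representation of rank one. By Rodier's heredity theorem, this representation is generic for the restriction of $\mathbf e\circ f_1$ to the long simple root. That restriction is the central character of our Heisenberg group. Hence $\chi=\xi_v$.

* **$\mathrm{SO}_{\rm odd}$ with no unpaired block.** Here $d=2k+1$, and the flag has at most $2k+1$ steps. So $d'=d$ and no middle piece is empty. Let $u$ be the top vector of $V_1$. The vector $f_1^ku$ is anisotropic, and it is orthogonal to the maximal isotropic member of a flag whose nilradical contains $f_1$. So it spans the anisotropic kernel of both $W'$ and $V_1$. Hence $V_{\rm an}=0$, and all middle pieces have length one.

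* **Orthogonal groups with two unpaired blocks.** Let $\sigma_0$ be the unramified representation given by these two blocks. It is a subquotient of the $\kappa$-half segment induced with a trivial representation. It is also a subquotient of the $1$-half segment induced with the character $\kappa\circ(\text{spinor norm})$. So its Jacquet modules remove initial parts of the two half segments, leaving $p$ and $p'$ characters, say. What remains is a subquotient of a representation induced from a character of $\mathrm{GL}_{p'}\times\mathrm{SO}(\text{Witt index }p)$. The same holds with $p$ and $p'$ interchanged.

  For non-split $\mathrm{SO}_{\rm even}$ the orbit is regular and $d=2k+1$. So $p=p'=0$, and the claim follows by counting dimensions. For $\mathrm{SO}_{\rm odd}$ we have $d=2k+3$. Counting steps gives $d'=d$, no empty middle piece, and $p,p'\ge1$. Since $\dim W'\le 2k+5$, all these lengths equal one and $\dim V_{\rm an}=2$.

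By the claim, the Borel exponents of $D_d\Pi_v$ are among the $\xi\nu^{1/2}\zeta$. Suppose that $\chi[x,y]$ has the middle piece $\chi\nu^z$. Multiply the strings (4.1) by $\nu^{1/2}$ and dualize the second. We obtain
$$\chi[x+\tfrac12,z-\tfrac12]\cup\chi[z+\tfrac12,y-\tfrac12]=\chi[x+\tfrac12,y-\tfrac12],$$
independently of $z$. This lowers both blocks of a pair by one.

Likewise, an unpaired block $(\chi,b)$ yields the half segment of $(\chi,b-1)$. For even $b$, the middle character $\chi\xi_v$ of the new block must still be accounted for. For unitary and symplectic $G(V)$ it is $1$, and for orthogonal $G(V)$ the middle characters are $1$ and $\kappa$. These are exactly the fixed entries of a Satake parameter of $G(V_v)$. So every unramified subquotient of $D_d\Pi_v$ has parameter $(\Psi^-\otimes\xi)_v$. In the fourth row of the table, we have also shown that $V_v$ is split exactly when $\det\Psi_v^-=1$.

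At a place that splits in $E\ne F$, the representation $\Pi_v$ of the general linear group is a subquotient of a product of $d$ segments. Use the same deformation, with $Z$ the projection onto a line. The nontrivial characters at $t=d$ now give a Jordan block of size $d+1$, so they contribute nothing by Lemma 4.1. The final representation $\sigma$ of $\mathrm{GL}_d$ is generic. Thus each segment leaves exactly its last character, and the conclusion is the same.

If $\mathcal D\ne0$, it has spherical vectors at almost all places. So $\Psi^-\otimes\xi$ is a parameter for $G(V)$, and the elements of $\mathcal D$ are of this type.

*Step 3: square-integrability.* Let $\varphi$ be a $K$-isotypic component of an element of $\mathcal D$. It has uniform moderate growth. By Step 1, its cuspidal components are exponential polynomials of bounded degree in the central variables. By Step 2, (Cl) and [JS1], they have only finitely many infinitesimal characters. So an ideal of finite codimension in the centre of the enveloping algebra kills all of them. It therefore kills $\varphi$ [MW2, I.3.4].

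Thus $\varphi$ is an automorphic form of type $\Psi^-\otimes\xi$. If it were not square-integrable, Lemma 3.1 would give a word of slope at least $\frac12$. This contradicts (6.3). ∎

## 7. Proof of Theorems A and B

We prove the following for all our groups, including $\mathrm{Mp}$, assuming (T) outside the unitary case:

$$\text{some irreducible }\pi\subset\mathcal A(\psi)\text{ has a partition }q\in\mathfrak p(\pi)\text{ with }q\ge\eta(\psi).\tag{$*$}$$

Theorems A and B then follow from the upper bound [JL3].

We use induction on $N$. Put $m=\lambda_1$. If $m=0$ there is nothing to prove. If $m=1$, take a character, or for $\mathrm{Mp}$ the elementary theta functions. Assume that $m\ge2$.

In type S with $m$ good, put $\beta=(\chi,1)$, where $\chi$ is given by (T) for $k=1$. If no $b_i$ equals $1$, take any quadratic $\chi$ such that $(\chi,2)$ is not in $\psi$. In all other cases let $\beta$ be empty.

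Two normalizations are needed. For unitary groups with $m$ even, twist $\psi^\pm$ by $\mu$; the descent undoes this twist. For $\mathrm{Mp}$, conjugation by $\mathrm{GSp}(F)$ shows that $(*)$ is invariant under quadratic twists of $\psi$, and so is (T). Twisting $\psi$ and $\chi$, we may then assume that $\det(\psi^-\boxplus\beta)=1$, and we may ignore $\xi$. For $\mathrm{Sp}$, the character $\xi$ is trivial by comparing determinants.

Now $\psi_0=\psi^-\boxplus\beta$ is a parameter of smaller dimension for a quasi-split group $G(V_0)$, with types O and S interchanged. It inherits (T). By induction, $\mathcal A(\psi_0)$ has a nonzero coefficient attached to some $f_0$ with partition $q_0\ge\eta(\psi_0)$. Let $\Pi\subset\mathcal A(\psi^+\boxplus\beta)$ on $G(W)$ be given by Proposition 5.2.

Choose bases $x_k,y_k$ $(0\le k<m)$ of the two dual isotropic spaces, with $(x_k,y_{m-1-k})=(-1)^k$ and all other pairings zero. Extend $f_0$ to $f\in\mathfrak g(W)$ by $fx_k=x_{k+1}$ and $fy_k=y_{k+1}$. Let $h$ be the evident neutral element. Let $Z$ be $1$ on the $x_k$, $-1$ on the $y_k$, and $0$ on $V_0$. Proposition 5.2 says that the integral over $(\mathfrak g^{h+tZ}_{>1},f)$ is nonzero on $\Pi$ for large $t$. By Lemma 6.1, it is nonzero for $t=1$ and for $t=0$.

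**Case 1: $m$ is good.** The group is then unitary or of type S. Choose $c\in F^\times$, except that for unitary groups with $m$ even we take $c\in E^\times$ of trace zero. Put
$$V_1=\operatorname{span}(x_k+cy_k),\qquad V_2=\operatorname{span}(x_k-cy_k),\qquad V=V_2\perp V_0 .$$
The spaces $V_1$ and $V_2$ are orthogonal, nondegenerate and $f$-stable. If $m$ is even, $V_2$ is hyperbolic. If $m$ is odd, its anisotropic line can be prescribed by the choice of $c$. So we can make $G(V)$ quasi-split.

Apply Lemma 6.2 and Proposition 6.3 with $d=m$. They give a nonzero coefficient on $\mathcal A(\psi)$ with partition $[m]\cup q_0$. By (2.1), $\eta(\psi)=(m,\eta(\psi_0))$, so $(*)$ holds.

**Case 2: type S, $m$ bad.** For $c\in F^\times$ and $0\le k\le m-2$, put
$$V_1=\operatorname{span}(x_{k+1}+cy_k),\qquad V_2=\operatorname{span}(x_0,\ x_{k+1}-cy_k,\ y_{m-1}),\qquad V=V_2\perp V_0 .$$
The spaces $V_1$ and $V_2$ are orthogonal and nondegenerate, of dimensions $m-1$ and $m+1$. As before, choose $c$ so that $G(V)$ is split.

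Let $f_1$ and $f_2$ be the components of $f$ in $\mathfrak g(V_1)$ and $\mathfrak g(V)$. Their partitions are $[m-1]$ and $[m+1]\cup q_0$. We have $h+Z=h_1+h_2$, with $h_i$ neutral for $f_i$. The difference $f-f_1-f_2$ maps the bottom line of $V_1$ to $V$, and $V$ to the top line of $V_1$. So it has $h_1$-weight $m-2\ge0$.

Lemma 6.2 and Proposition 6.3 therefore apply with $d=m-1$. By (2.1), $\eta(\psi)=(m+1,\eta(\psi_0))$, so $(*)$ holds.

**Case 3: type O.** Here $m$ is bad, and $G(W)$ is $\mathrm{SO}_{\rm odd}$ or $\mathrm{Mp}$. We have $[m,m]\cup q_0\in\mathfrak p(\Pi)$. We use the raising theorem of Jiang, Liu and Savin [JLS, Corollary 6.6 and §§7–11]. For these two groups it implies the following. If a partition in $\mathfrak p(\Pi)$ has bad largest part $n$, then replacing a pair $(n,n)$ by $(n+1,n-1)$ gives a partition in $\mathfrak p(\Pi)$.

Hence $\mathfrak p(\Pi)$ contains a partition that dominates $[m,m]\cup q_0$ and has largest part at least $m+1$. We may take this part to be good, by raising it if necessary. By Proposition 6.3 it is at most $m+2$, so it equals $m+1$. Write the partition as $(m+1,q)$.

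A Jordan block of good size splits off rationally. So $W=V_1\perp V$ with $\dim V_1=m+1$. In the orthogonal case $W$ and $V_1$ have anisotropic kernels of dimension one, so $G(V)$ is quasi-split. By Lemma 6.2 and Proposition 6.3, $\mathcal A(\psi)$ has a nonzero coefficient with partition $q$.

The partial sums of $q$ dominate those of the sequence $(m-1,\eta(\psi_0))$. If $\lambda_2<m$, this sequence is $\eta(\psi)$. If $\lambda_2=m$, it is $(m-1,m+1,\langle\lambda_3,\dots\rangle)$. In that case $q_1+q_2\ge2m$ forces $q_1\ge m$, and so $q\ge(m,m,\langle\lambda_3,\dots\rangle)=\eta(\psi)$. This proves $(*)$. ∎

## 8. Proof of Theorem C

Put $a=\sum a_i$, summing over $\tau_1,\dots,\tau_r$. The group is $\mathrm{Sp}_{2a}$. We have $(\lambda_1,\lambda_2)=(a+1,a)$ and $\eta(\psi)=[a,a]$.

(1) The stated condition is exactly (T), so it is sufficient by Theorem B.

Conversely, suppose that $[a,a]\in\mathfrak p(\Pi)$ for some irreducible $\Pi\subset\mathcal A(\psi)$. Apply Lemma 6.2 and Proposition 6.3 with $d=a$. They give a globally generic discrete representation of $\mathrm{Mp}_a$ with parameter $\boxplus_i(\tau_i\otimes\xi,1)$. It is cuspidal, because any word would have slope $0$.

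We now use [GRS, Chapter 11]. For a suitable additive character, the lift of a globally generic cuspidal representation of $\mathrm{Mp}_a$ either contains $\nu^{1/2}\boxplus\nu^{-1/2}$, or is a sum of cuspidal representations with nonzero central $L$-values. The first alternative is excluded here. Changing the additive character twists the lift by a quadratic character. This gives the required $\chi$.

(2) For a level one eigenform of weight $k$, the twist by a quadratic character $\chi$ has root number $i^k\chi(-1)$. The root numbers for $k=12$ and $k=18$ are therefore opposite for every $\chi$. One of the two central values always vanishes, and sharpness fails by (1).

It remains to show that $\mathcal A(\psi)\ne0$. The Saito–Kurokawa lift of the weight $18$ form is Igusa's Siegel cusp form of weight $10$. It gives a cuspidal representation $\pi$ of $\mathrm{Sp}_4$, unramified at all primes, with parameter $(\tau_2,2)\boxplus(1,1)$. On sections spherical at all primes, the intertwining operator of $\tau_1\nu^s\rtimes\pi$ is $M_\infty(s)$ times
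$$\frac{L(s-\frac12,\tau_1\times\tau_2)\,L(s,\tau_1)\,\zeta(2s)}{L(s+\frac32,\tau_1\times\tau_2)\,L(s+1,\tau_1)\,\zeta(2s+1)},$$
where the archimedean factors are omitted.

The gamma factor $\Gamma_{\mathbb C}(s+14)\Gamma_{\mathbb C}(s+3)$ of $\tau_1\times\tau_2$ is finite at $0$. So the functional equation gives $L(0,\tau_1\times\tau_2)\ne0$. Also $L(\frac12,\tau_1)\neq0$, because $\Delta(iy)>0$ for $y>0$. Sections supported in the open cell show that $M_\infty(s)$ does not vanish at $\frac12$. Hence the Eisenstein series has a pole at $s=\frac12$, and Proposition 5.1 gives $\mathcal A(\psi)\neq0$. ∎
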